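\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cR{\mathcal{R}}
\def\be{\mathbf{e}}
\def\eps{\varepsilon}
\def\ka{\kappa}
\def\Var{\operatorname{Var}}

\begin{document}
\title{THE PERIODIC LORENTZ GAS BEYOND THE BOLTZMANN--GRAD LIMIT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the periodic Lorentz gas a particle is reflected by balls of radius $r$ centred on a lattice in $\R^d$. Marklof and T\'oth proved that if first $r\to0$ and then the time $T\to\infty$, its path, scaled by $\sqrt{T\log T}$, converges to Brownian motion. We show that in the plane the same holds when $r\to0$ and $T\to\infty$ together, with no relation between the two. In every dimension we show that the Boltzmann--Grad approximation holds with a polynomial error up to time $r^{-\delta}$, which gives the joint limit in that range.
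\end{abstract}
\maketitle

\section{\bf Introduction}

Let $\cL\subset\R^d$, $d\geq2$, be a lattice of covolume one. Around each of its points we put a ball of small radius $r$, called a scatterer. A point particle moves with unit speed outside the scatterers and is reflected elastically by them. This is the periodic Lorentz gas. We take the initial position uniformly distributed outside the scatterers modulo $\cL$, and the initial velocity independent and uniform on the sphere. The mean free path has order $r^{1-d}$, so we rescale the trajectory $q(t)$ and put
$$X_r(t)=r^{d-1}\big(q(r^{1-d}t)-q(0)\big).$$

Free flights can be arbitrarily long, and this makes the particle spread faster than $\sqrt T$. For $d=2$ and fixed $r$, a central limit theorem with normalization $\sqrt{T\log T}$ was predicted by Bleher \cite{Bl} and proved by Sz\'asz and Varj\'u \cite{SV}. Chernov and Dolgopyat \cite{CD} proved the corresponding invariance principle. The opposite regime, $r\to0$ at fixed time, is the Boltzmann--Grad limit. Boca and Zaharescu \cite{BZ} found the law of one planar flight in this limit, with an error term, and Marklof and Str\"ombergsson \cite{MS1,MS2} found the limit of the whole process in all dimensions. To recall the results, let $\mathrm v_{d-1}$ be the volume of the unit ball of $\R^{d-1}$ and put
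$$\Sigma_d^2=\frac{2^{1-d}\,\mathrm v_{d-1}}{d^2(d+1)\zeta(d)},\qquad W_{r,T}(t)=\frac{X_r(tT)}{\Sigma_d\sqrt{T\log T}}\quad(0\leq t\leq1).$$
In particular $\Sigma_2^2=1/(2\pi^2)$.

\begin{Thm}[\cite{MS2}, \cite{MT}]\label{known} Let $d\geq2$.
\begin{itemize}
\item[(i)] As $r\to0$, the process $X_r$ converges in distribution to a random flight $\Xi$.
\item[(ii)] As $T\to\infty$, the process $\Xi(tT)/(\Sigma_d\sqrt{T\log T})$ converges in distribution in $C([0,1],\R^d)$ to standard Brownian motion.
\end{itemize}
\end{Thm}
(In these papers the rescaled initial position has a fixed density. Modulo $\cL$ such a law tends to ours in total variation.)

We shall use the following description of $\Xi$, which also comes out of our proof. Write $z=(z_\perp,z_d)\in\R^{d-1}\times\R$ and $\be=(0,1)$. For a lattice or affine lattice $\Lambda$ and $|w|\leq1$, let $z(\Lambda,w)$ be the lowest point of $\Lambda$ in the cylinder $\{|z_\perp-w|<1,\ z_d>0\}$. Put $s(w)=(w,\sqrt{1-|w|^2})$, and let $S(w)$ be the reflection in the hyperplane orthogonal to $s(w)$. Let $\Lambda_1$ be a Haar random affine lattice and $\Lambda_2,\Lambda_3,\dots$ Haar random lattices, all independent and of covolume one. Define
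\begin{equation}\label{chain}
z_n=z(\Lambda_n,\tilde w_{n-1}),\quad \tilde\xi_n=(z_n)_d,\quad \tilde w_n=(z_n)_\perp-\tilde w_{n-1},\quad \tilde K_n=\tilde K_{n-1}S(\tilde w_n),
\end{equation}
starting from $\tilde w_0=0$ and an independent $\tilde K_0\in{\rm O}(d)$ with $\tilde K_0\be$ uniform. The $n$-th flight of $\Xi$ has velocity $\tilde K_{n-1}\be$ and length $\tilde\xi_n$.

Theorem \ref{known} says nothing when $r\to0$ and $T\to\infty$ at the same time. The problem of interpolating between the two iterated limits is discussed in \cite{LT,BBT}. Lutsko and T\'oth \cite{LT} treated randomly placed scatterers in $\R^3$, up to a time which is a power of $1/r$. For the planar periodic gas, B\'alint, Bruin and Terhesiu \cite{BBT} proved a joint central limit theorem when $r\to0$ sufficiently slowly. The restriction comes from the lack of control on the rate of mixing as $r\to0$.

Our first result solves the interpolation problem in the plane.

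\begin{Thm}\label{plane}
Let $d=2$. As $r\to0$ and $T\to\infty$ in any manner, $W_{r,T}$ converges in distribution in $C([0,1],\R^2)$ to standard Brownian motion.
\end{Thm}

It rests on a mixing estimate which is uniform in $r$. Let $m_i\in\cL$ be the vector joining the centres of two consecutive scatterers hit by the particle. Under the invariant measure of the collision map, $(m_i)$ is a stationary sequence. Let $\beta_r(n)$ be the supremum, over $k$ and $l$, of the total variation distance between the joint law of $(m_{-k},\dots,m_{-1})$ and $(m_n,\dots,m_{n+l})$ and the product of their laws.

\begin{Thm}\label{mixing}
Let $d=2$. There are $C,r_0>0$ and $\lambda<1$, depending only on $\cL$, such that $\beta_r(n)\leq C\lambda^n$ for all $r<r_0$ and $n\geq0$.
\end{Thm}

For each fixed $r$, exponential decay of correlations is due to Chernov \cite{C}. The uniformity comes from an effective form of Theorem \ref{known}(i), which holds in all dimensions.

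\begin{Thm}\label{coupling}
There is $\delta>0$, depending only on $d$, such that for all small $r$ the processes $X_r$ and $\Xi$ can be coupled so that
$$\mathbb P\Big(\sup_{t\leq r^{-\delta}}|X_r(t)-\Xi(t)|>r^\delta\Big)\leq r^\delta.$$
\end{Thm}

Together with Theorem \ref{known}(ii) this gives at once

\begin{Cor}\label{alld}
Let $d\geq2$. If $T\to\infty$ and $T\leq r^{-\delta}$, then $W_{r,T}$ converges in distribution to standard Brownian motion.
\end{Cor}

To our knowledge this is the first joint limit with an explicit range for $d\geq3$. The exponent $\delta$ is small, and for $d\geq3$ the range $T>r^{-\delta}$ remains open.

The starting point is the method by which Li \cite{L} made Marklof's limit theorem for Frobenius numbers effective. One thickens an arithmetic condition into a Lipschitz function on the space of lattices, applies equidistribution of expanding horospheres with a power saving, and pays for the thickening by the measure of a neighbourhood of the boundary. Here this must be repeated at every collision, conditionally on the past. We achieve that by thickening the outgoing direction too. If we record it with a small random error, then the conditional law of the particle is again, almost exactly, the uniform measure on a piece of a horosphere.

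In the plane we go on to remove the restriction on time. For this we adapt the standard families of Chernov and Dolgopyat \cite{CD}, the bounded variation estimates of Rychlik \cite{R}, and the comparison of nearby curves used by Demers and Liverani \cite{DL}. Deducing a spectral gap from a limiting system is in the spirit of Keller and Liverani \cite{KL}.

\textbf{Organization of the paper} Section 2 contains the results on the space of lattices. In Section 3 we iterate them and prove Theorem \ref{coupling}. Sections 4 and 5 concern the plane and prove Theorems \ref{mixing} and \ref{plane}.

\textbf{Notation} Constants denoted by $C$ or implied by $\ll$ and $O(\cdot)$ depend only on $d$ and $\cL$, and $r$ is always small in terms of these. The open ball of radius $\eps$ about $0$ in $\R^{d-1}$ is $B(\eps)$.

\section{\bf Expanding Horospheres and Random Lattices}

Let $G={\rm SL}_d(\R)$, with a right invariant Riemannian metric. Let $\Omega=G/{\rm SL}_d(\Z)$ be the space of lattices of covolume one and $\mu$ its Haar probability measure. We write $\|\varphi\|_{Lip}$ for the sum of the supremum norm and the Lipschitz constant of $\varphi$. For $u\in\R^{d-1}$ put
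$$D(r)=\begin{pmatrix}r^{-1}1_{d-1}&0\\0&r^{d-1}\end{pmatrix},\qquad n(u)=\begin{pmatrix}1_{d-1}&-u\\0&1\end{pmatrix},$$
so that $D(r)n(u)=n(r^{-d}u)D(r)$. The spectral gap of $L^2(\Omega)$ and \cite[Theorem A.4]{KM} give the following.

\begin{Thm}\label{km}
There is $\alpha_1>0$ such that for $0<r<1$ and bounded Lipschitz functions $\varphi,\psi$ on $\Omega$,
$$\Big|\int\varphi(D(r)x)\psi(x)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\ll r^{\alpha_1}\|\varphi\|_{Lip}\|\psi\|_{Lip}.$$
\end{Thm}

The next statement is proved by Margulis' thickening argument, as in \cite{KM,L}. Let $\alpha_2=\min(\alpha_1/(d^2+1),1/2)$.

\begin{Prop}\label{horo}
For all $K\in{\rm O}(d)$, all small $\eps$ and all bounded Lipschitz $\varphi$,
$$\Big|\frac1{{\rm vol}\,B(\eps)}\int_{B(\eps)}\varphi(D(r)n(u)K\cL)\,du-\int\varphi\,d\mu\Big|\ll\eps^{-1}r^{\alpha_2}\|\varphi\|_{Lip}.$$
\end{Prop}
\begin{proof}
Put $\varrho=r^{\alpha_2}$. We may assume $\varrho<\eps/2$. Choose a probability density $f$ supported in $B(\eps)$, within $O(\varrho/\eps)$ of the uniform density in $L^1$, with $\|f\|_\infty\ll\varrho^{1-d}$ and $\|f\|_{Lip}\ll\varrho^{-d}$. Let $H'$ be the group of block lower triangular matrices in $G$, and let $f'$ be a bump function at scale $\varrho$ about the identity of $H'$.

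The lattices $K\cL$ lie in a compact set, so $(h,u)\mapsto hn(u)K\cL$ is injective on a fixed neighbourhood of $(1,0)$ in $H'\times\R^{d-1}$. In these coordinates $\mu$ is the product of a left Haar measure and $du$. Define $\psi(hn(u)K\cL)=f'(h)f(u)$, with $f'$ normalized so that $\int\psi\,d\mu=1$. Then $\|\psi\|_{Lip}\ll\varrho^{-d^2}$. Conjugation by $D(r)$ does not expand $H'$, so
$$\int\varphi(D(r)x)\psi(x)\,d\mu=\int\varphi(D(r)n(u)K\cL)f(u)\,du+O(\varrho\|\varphi\|_{Lip}).$$
By Theorem \ref{km} the total error is $O(\varrho/\eps+\varrho^{-d^2}r^{\alpha_1})\|\varphi\|_{Lip}$, as required.
\end{proof}

From now on we fix
$$\ka=r^{\alpha_2/10},\qquad\eps=\ka^6,$$
and note that $r\leq\ka^{20}$. Let $\chi$ be a probability measure on $G$ supported in $\{\|g-1\|\leq\ka^3\}$, whose density is a smooth bump function at this scale. In total variation, its right translates satisfy
\begin{equation}\label{chi}
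\|\chi h-\chi\|\ll\ka^{-3}\|h-1\|.
\end{equation}

\begin{Cor}\label{tv}
Let $u$ be uniform in $B(\eps)$, and let $g$ be independent of $u$ with law $\chi$. For every $K\in{\rm O}(d)$ the law of $gD(r)n(u)K\cL$ is within $O(\ka)$ of $\mu$ in total variation. If $p$ is independent and uniform modulo $\cL$, the law of $gD(r)n(u)K(\cL-p)$ is within $O(\ka)$ of Haar measure on affine lattices.
\end{Cor}
\begin{proof}
If $F$ is measurable and $|F|\leq1$, then $\varphi(x)=\int F(gx)\,d\chi(g)$ has the same integral as $F$, and $\|\varphi\|_{Lip}\ll\ka^{-3}$ by \eqref{chi}. Apply Proposition \ref{horo}. In the affine case the translation part is exactly uniform, given $u$ and $g$.
\end{proof}

We next describe the lattices for which $z(\Lambda,w)$ is stable under perturbation.

\begin{Def}
Let $\Lambda$ be a lattice or an affine lattice, and $|w|\leq1$. The pair $(\Lambda,w)$ is regular if
\begin{itemize}
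\item[(a)] neither $\Lambda$ nor $\Lambda-\Lambda$ has a non-zero point with $|z_\perp|\leq4$ and $|z_d|\leq\ka$;
\item[(b)] $\Lambda$ has no point with $\big||z_\perp-w|-1\big|\leq\ka$ and $0<z_d\leq2\ka^{-1/2}$;
\item[(c)] $\Lambda$ has a point with $|z_\perp-w|<1$ and $0<z_d\leq\ka^{-1/2}$.
\end{itemize}
\end{Def}

\begin{Lem}\label{regular}
For each $w$, a Haar random lattice or affine lattice gives a regular pair with probability $1-O(\ka^{1/2})$.
\end{Lem}
\begin{proof}
By Siegel's formula \cite{S}, the mean number of non-zero points in a set is its volume. This handles (a) and (b). The probability of missing a set of volume $V$ is $O(1/V)$, by \cite{AM} for lattices and \cite{A} for affine lattices. This handles (c).
\end{proof}

\begin{Lem}\label{stable}
Let $(\Lambda,w)$ be regular, let $z=z(\Lambda,w)$, and let $h\in G$ satisfy $\|h-1\|\leq\ka^2$. Then $|(hz)_\perp-w|\leq1-\ka/2$ and $(hz)_d\geq\ka/2$. Moreover $hz$ is the only non-zero point of $h\Lambda$ in
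$$\{x:\ |x_\perp-w|\leq1+\ka/2,\ \ -\ka/2\leq x_d\leq(hz)_d+\ka/2\}.$$
\end{Lem}
\begin{proof}
We have $|z_\perp-w|<1-\ka$ and $\ka<z_d\leq\ka^{-1/2}$. The maps $h^{\pm1}$ move points of norm at most $2\ka^{-1/2}$ by less than $\ka/10$. This proves the first statement. If $hz'\neq0$ lies in the displayed set and $z'\in\Lambda$, then $|z'_\perp-w|<1+\ka$ and $-\ka<z'_d<z_d+\ka$. By (a) we have $z'_d>0$, and then $|z'_\perp-w|<1$ by (b). Hence $z'_d\geq z_d$, and (a) applied to $z'-z$ gives $z'=z$.
\end{proof}

\section{\bf Beams of Rays and the Effective Boltzmann--Grad Limit}

For $u\in B(\eps)$ let $v(u)$ be the unit vector in the direction $(u,1)$. Let $\pi_ux=x_\perp-x_du$ be the projection along $v(u)$.

\begin{Def}
A beam is a triple $(p,K,\beta)$, where $p\in\R^d$, $K\in{\rm O}(d)$, and $\beta:B(\eps)\to\R^d$ is $C^1$ with $\|d\beta\|\leq\ka^{-1}$. We require that either $p\in\cL$, $|\beta|=1$ and $\beta(u)\cdot v(u)>0$, or else $p\notin\cL$ and $\beta=0$. In the second case the beam is called a point source. The ray $u$ starts at $p+rK\beta(u)$ with velocity $Kv(u)$. We put
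$$w=\beta(0)_\perp,\qquad\Lambda(u)=D(r)n(u)K^{-1}(\cL-p).$$
\end{Def}

When discussing a single beam we use coordinates in which $p=0$ and $K=1$. Note that $\pi_u\beta(u)=w+O(\ka^5)$.

\begin{Lem}\label{hit}
Suppose that $(\Lambda,w)$ is regular and $\Lambda(u)=h\Lambda$ with $\|h-1\|\leq\ka^2$. Then the ray $u$ first hits the scatterer whose centre $y$ satisfies $D(r)n(u)y=hz(\Lambda,w)$. We have $y_d\geq\ka r^{1-d}/2$, and the outgoing velocity $v^+(u)$ satisfies $|v^+(u)-v(u)|\geq\ka^{1/2}$.
\end{Lem}
\begin{proof}
Let $y$ be any centre and $z=D(r)n(u)y$. The distance from $y$ to the line of the ray is $r|z_\perp-\pi_u\beta(u)|(1+O(\eps^2))$. If the line meets this scatterer at $x$, then $r^{d-1}x_d=z_d+O(r^d)$. Along the ray $x_d$ increases from a value $O(r)$. So Lemma \ref{stable} identifies the first scatterer hit and bounds $y_d$. The line passes within $(1-\ka/3)r$ of its centre, whence $|v^+-v|\geq2\sqrt{\ka/3}$.
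\end{proof}

Put $\omega(u,v')=(v'-v(u))/|v'-v(u)|$. The scatterer at $y$ reflects the line of the ray $u$ into the direction $v'$ exactly when this line passes through $y+r\omega(u,v')$. This is the equation
\begin{equation}\label{fix}
u=\frac{y_\perp}{y_d}-\frac r{y_d}H(u,v'),\qquad H(u,v')=\pi_u\big(\beta(u)-\omega(u,v')\big).
\end{equation}
If $y_d\geq\ka r^{1-d}/2$ and $|v'-\be|\geq\ka^{1/2}/3$, then
\begin{equation}\label{Hb}
\frac r{y_d}\leq\frac{2r^d}\ka\leq\ka^{30},\qquad|H|\leq3,\qquad\|\partial_uH\|\ll\ka^{-1},\qquad\|\partial_{v'}H\|\ll\ka^{-1/2}.
\end{equation}
The right side of \eqref{fix} is then a contraction in $u$.

Let $\mathcal C(v^*)$ be the open spherical cap of angular radius $\arctan\eps$ about $v^*$. We call $(y,v^*)$ \emph{admissible} if $y_d\geq\ka r^{1-d}/2$, if $|v^*-\be|\geq\ka^{1/2}/2$, and if for every $v'\in\mathcal C(v^*)$ some ray of the beam first hits $y$ and leaves it with velocity $v'$. By \eqref{Hb} this ray $u(v')$ is unique and is a $C^1$ function of $v'$. We write $u^*=u(v^*)$.

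\begin{Lem}\label{child}
Let $(y,v^*)$ be admissible and $z^*=D(r)n(u^*)y$. The Jacobian of $v'\mapsto u(v')$ varies on $\mathcal C(v^*)$ by a factor $1+O(\ka^5)$. The outgoing rays with velocity in $\mathcal C(v^*)$ form a beam with frame $KS(w^\circ)$ and parameter $w^+$, where both $w^\circ$ and $w^+$ are equal to $z^*_\perp-w+O(\ka^5)$.
\end{Lem}
\begin{proof}
Write $\tau=r/y_d$. From \eqref{fix} we get $du=-\tau(1+\tau\partial_uH)^{-1}\partial_{v'}H$. For fixed $u$, the projection of $\omega(u,v')$ to $v(u)^\perp$ has length $\cos(\vartheta/2)$, where $\vartheta$ is the angle between $v'$ and $v(u)$. In polar coordinates one finds that its Jacobian with respect to $v'$ is $\frac14|v'-v(u)|^{3-d}$. Therefore
$$|\det du|=\tfrac14\tau^{d-1}|v'-v(u)|^{3-d}\sqrt{1+|u|^2}\;|\det(1+\tau\partial_uH)|^{-1},$$
and the first statement follows from \eqref{Hb}.

Define $w^\circ$ by $\omega(0,v^*)=-s(w^\circ)$, so that $S(w^\circ)\be=v^*$. In the new frame the outgoing rays start at $\beta^+=S(w^\circ)\omega(u(v'),v')$, whose derivative is $O(\ka^{-1/2})$. So they form a beam. Since $\omega(u^*,v^*)=-s(w^\circ)+O(\ka^5)$, we have $w^+=w^\circ+O(\ka^5)$. Finally, \eqref{fix} says that $z^*_\perp=H(u^*,v^*)=w+w^\circ+O(\ka^5)$.
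\end{proof}

\begin{Lem}\label{adm}
Suppose that $|u|<\eps-\ka^{20}$, that $\|g-1\|\leq\ka^3$, and that $(g\Lambda(u),w)$ is regular. Let $y$ be the scatterer hit by the ray $u$. Then $(y,v^*)$ is admissible for every $v^*\in\mathcal C(v^+(u))$, and $r^{-d}|u^*-u|\leq\ka^4$.
\end{Lem}
\begin{proof}
Lemma \ref{hit} with $h=g^{-1}$ gives the required bounds on $y_d$ and $v^*$. Let $v'\in\mathcal C(v^*)$. The closed ball of radius $3r/y_d$ about $y_\perp/y_d$ contains $u$, so it lies in $B(\eps)$. By \eqref{Hb}, equation \eqref{fix} has a solution $u'$ in this ball. Since $|v'-v^+(u)|\leq2\eps$, we get $r^{-d}|u'-u|\ll\eps\ka^{-3/2}=\ka^{9/2}$. Now $\Lambda(u')=h\,g\Lambda(u)$ with $h=n(r^{-d}(u'-u))g^{-1}$. By Lemma \ref{hit} the ray $u'$ first hits $y$, and by \eqref{fix} it leaves with velocity $v'$.
\end{proof}

\begin{Prop}\label{iterate}
Let $N=\lfloor\ka^{-1/8}\rfloor$. Choose a ray of a beam $(p,K_0,\beta)$ according to a density on $B(\eps)$ which varies by a factor $1+O(\ka^5)$. For a point source, let $p$ be independent and uniform modulo $\cL$. Let $r^{1-d}\xi_n$ be the length of the $n$-th flight, and let $v_n$ and $\omega_n$ be the outgoing velocity and the outer unit normal at the $n$-th collision.

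Start the chain \eqref{chain} at $(K_0,\beta(0)_\perp)$, taking $\Lambda_1$ to be affine for a point source and a lattice otherwise. The trajectory and the chain can be coupled so that, with probability $1-O(\ka^{3/8})$, for all $n\leq N$,
$$\tilde\xi_n\leq\ka^{-1/2},\qquad|\xi_n-\tilde\xi_n|\ll\ka^2,\qquad|v_n-\tilde K_n\be|+|\omega_n-\tilde K_ns(\tilde w_n)|\ll\ka^{7/8}.$$
\end{Prop}
\begin{proof}
{\bf Step (i)} A sequence of beams.

Suppose that after $n-1$ collisions the particle is the ray $u_{n-1}$ of a beam with frame $K_{n-1}$, parameter $w_{n-1}$ and lattices $\Lambda(\cdot)$. Let $y_n$ be the next scatterer. Draw $v_n^*$ uniformly from the cap about the outgoing velocity, and draw an independent $g_n$ with law $\chi$. If $(y_n,v_n^*)$ is admissible, let the $n$-th beam be the one given by Lemma \ref{child}, and put
$$\Lambda_n^*=g_n\Lambda(u^*).$$
In all other cases, including a start inside a scatterer, we stop, and we let $\Lambda^*_n,\Lambda^*_{n+1},\dots$ be new independent Haar samples.

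Let $\cF_0$ be trivial. For $n\geq1$ let $\cF_n$ be generated by $p$ and by $y_i,v_i^*,g_i,\Lambda_i^*$ for $i\leq n$. Suppose that we have not stopped by time $n$. The relation $v^*\in\mathcal C(v')$ is symmetric. So by Bayes' formula, conditioning on $(y_n,v_n^*)$ restricts the law of $u_{n-1}$ to the set $u(\mathcal C(v_n^*))$. By Lemma \ref{child} and induction, the density of $u_n$ on $B(\eps)$, given $\cF_n$, varies by a factor $1+O(n\ka^5)$.

{\bf Step (ii)} The lattices $\Lambda_n^*$ are almost independent.

Condition on $\cF_{n-1}$, and suppose that we have not stopped. By Step (i) and Corollary \ref{tv}, the law of $g_n\Lambda(u_{n-1})$ is within $O(\ka)$ of Haar measure. By Lemmas \ref{regular} and \ref{adm}, with probability $1-O(\ka^{1/2})$ we do not stop at time $n$ and $r^{-d}|u^*-u_{n-1}|\leq\ka^4$. This event does not involve $g_n$. On it $\Lambda(u^*)=h\Lambda(u_{n-1})$, where $\|h-1\|\leq\ka^4$ and $h$ does not involve $g_n$ either. By \eqref{chi}, replacing $u_{n-1}$ by $u^*$ changes the law of $g_n\Lambda(u_{n-1})$ by $O(\ka^{1/2})$ in all. Hence the conditional law of $\Lambda_n^*$ is within $O(\ka^{1/2})$ of Haar measure. In particular $(\Lambda_n^*,w_{n-1})$ is regular with probability $1-O(\ka^{1/2})$.

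It follows that the law of $(\Lambda^*_1,\dots,\Lambda^*_N)$ is within $O(N\ka^{1/2})$ of that of $(\Lambda_1,\dots,\Lambda_N)$. We couple the two sequences maximally. With probability $1-O(\ka^{3/8})$ they coincide, we never stop, and all pairs $(\Lambda_n,w_{n-1})$ are regular.

{\bf Step (iii)} Comparison with the chain.

We work on this event. Put $\bar z_n=z(\Lambda_n,w_{n-1})$. Lemma \ref{hit}, applied to the ray $u^*$ with $h=g_n^{-1}$, shows that the point $z^*$ of Lemma \ref{child} is $g_n^{-1}\bar z_n=\bar z_n+O(\ka^{5/2})$. Thus
$$w_n=(\bar z_n)_\perp-w_{n-1}+O(\ka^{5/2}),\qquad\xi_n=(\bar z_n)_d+O(\ka^{5/2}).$$
As long as $|w_{n-1}-\tilde w_{n-1}|<\ka/2$, Lemma \ref{stable} with $h=1$ gives $z_n=\bar z_n$. By induction $|w_n-\tilde w_n|\ll n\ka^{5/2}\leq\ka^2$ for all $n\leq N$. The maps $s$ and $S$ are H\"older of exponent $1/2$, and errors in a product of orthogonal matrices add. Hence $\|K_n-\tilde K_n\|\ll N\ka$. Finally $v_n=K_n\be+O(\eps)$ and $\omega_n=K_ns(w_n)+O(\ka^5)$.
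\end{proof}

\begin{flushleft}{\bf Proof of Theorem \ref{coupling}:}\end{flushleft}
Taking $q(0)$ uniform modulo $\cL$ changes the initial law by $O(r^d)$. Draw $v_0^*$ uniformly from the cap about the initial velocity, and choose a frame with $K_0\be=v_0^*$. Then $v_0^*$ is uniform on the sphere. Given $v_0^*$, we have a point source as in Proposition \ref{iterate}. The chain started at $(K_0,0)$ gives the flight $\Xi$ described by \eqref{chain}. Its law does not depend on the choice of frame, because Haar measure is ${\rm O}(d)$-invariant.

On the good event, the first $N$ collision times of $X_r$ and $\Xi$ differ by $O(N\ka^2)$. Integrating the difference of the velocities up to the $N$-th collision gives
$$|X_r(t)-\Xi(t)|\ll N\ka^{-1/2}\ka^{7/8}+N^2\ka^2\ll\ka^{1/4}.$$
Let $c=1/(2\mathrm v_{d-1})$. By Siegel's formula, $\tilde\xi_n>c$ with probability at least $1/2$, given the past. So $\tilde\xi_1+\dots+\tilde\xi_N\geq cN/4$ with probability at least $1-e^{-N/8}$. The theorem follows with $r^\delta=\ka^{1/10}$. It also shows that the flight \eqref{chain} is the limit in Theorem \ref{known}(i). \hfill$\Box$

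\section{\bf Standard Families and Uniform Mixing}

From now on $d=2$. Put $e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=(-\sin\theta,\cos\theta)$. A point $(\theta,w)$ of $M=(\R/2\pi\Z)\times(-1,1)$ represents the particle leaving the scatterer at $0$ with velocity $e_\theta$, on the line $\langle\,\cdot\,,e_\theta^\perp\rangle=rw$. For $m\in\cL$ let
$$\phi_m(\theta,w)=w-r^{-1}\langle m,e_\theta^\perp\rangle .$$
The next scatterer $m=m(\theta,w)$ minimizes $\langle m,e_\theta\rangle>0$ subject to $|\phi_m|<1$. It exists unless $e_\theta$ is a lattice direction. It is primitive, and $|\theta-\arg m|\ll r/|m|$. The collision map is
$$\Phi(\theta,w)=(\theta+2\arccos w',\,w'),\qquad w'=\phi_m(\theta,w).$$
It preserves $\nu=d\theta\,dw/4\pi$, and $m_i=m\circ\Phi^i$. We put
$$\xi_m=r|m|,\qquad\gamma_m=\frac r{|m|}\min(1,\xi_m^{-1/2}).$$

\begin{flushleft}\textbf{Long Flights}\end{flushleft}

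The corridor picture of \cite{Bl,SV} holds uniformly in $r$ in the following form.

\begin{Lem}\label{corridor}
There is $R_0$ with the following properties.
\begin{itemize}
\item[(i)] If $m=m(\theta,w)$ and $\xi_m\geq R_0$, then $1-|w|$ and $1-|w'|$ are $O(1/\xi_m)$. Moreover there is a unique $p\in\cL$ with $|p|\leq1/r$, $|p\wedge m|=1$ and $\langle p,m\rangle>0$.
\item[(ii)] For every $m$ with $\xi_m\geq R_0$ which has such a $p$,
$$\nu\{m(\theta,w)=m\}=\frac{r^2}{4\pi\xi_m^3}\Big((1-2r|p|)_+^2+O(1/\xi_m)\Big).$$
\end{itemize}
\end{Lem}
\begin{proof}
Use the area preserving coordinates $x=r^{-1}\langle\,\cdot\,,e_\theta^\perp\rangle$ and $y=r\langle\,\cdot\,,e_\theta\rangle$. By symmetry let $w\geq0$. We have $m=(x_m,y_m)$ with $x_m=w-w'$ and $y_m=\xi_m+O(r^4/\xi_m)$. The rectangle $Q=(w-1,w+1)\times(0,y_m)$ contains no lattice point.

By Minkowski's theorem there is a primitive vector $p=(-a,b)$ with $|a|\leq8/y_m$ and $0\leq b\leq y_m/8$. Here $b>0$, since $\cL$ has no vector of length $O(r)$. As $p\notin Q$, we get $0<1-w\leq a$. The lattice points lie on the rows $bx+ay=j$, $j\in\Z$, and are spaced by $p$ on each row. If $b\geq1$, some row crosses the height $y_m/2$ at $|x-w|\leq1/2$, and so has a lattice point in $Q$. Hence $b<1$.

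The rows $j\leq0$ have no lattice point with $x>w-1$ and $y>0$. If $m$ lay on a row $j\geq2$, the row $j-1$ would run from $x>1$ at height $0$ to $x<w$ at height $y_m$, and would have a lattice point in $Q$. So $m$ lies on row $1$. Since also $m-p\notin Q$, we obtain
\begin{equation}\label{cell}
1-a\leq w<1,\qquad x_m<w+1\leq x_m+a,\qquad ay_m=1-bx_m.
\end{equation}
Thus $1+w'\leq a$, $x_m=2+O(a)$ and $b\leq1/2+O(a)$. This proves (i), except for uniqueness. If $p$ and $p'$ both qualify, one of $p\pm p'$ is a multiple of $m$ shorter than $m$, which forces $p=p'$.

Conversely, for a basis $p,m$ with $0<b\leq1$ and $a$ small, the same inspection of the rows shows that \eqref{cell} implies $m(\theta,w)=m$. The sign of $p\wedge m$ decides whether \eqref{cell} or its mirror image applies. For given $m$ and $p$, and $x_m=2+O(1/\xi_m)$, we have $a=(1-2r|p|)/\xi_m+O(\xi_m^{-2})$. For constant $a>0$ the inequalities in \eqref{cell} cut out a set of area $a^2$ in the $(w,x_m)$-plane. Since $|\partial x_m/\partial\theta|=y_m/r^2$, part (ii) follows.
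\end{proof}

\begin{Lem}\label{count}
\begin{itemize}
\item[(i)] Let $I$ be an arc. The sum of $\gamma_m$ over all values of $m(\theta,w)$ with $\theta\in I$ is $O(r+|I|)$.
\item[(ii)] For $R\geq1$, the sum of $\gamma_m$ over all values with $\xi_m\geq R$ is $O(R^{-1/2})$, and $\nu\{\xi_m\geq R\}\ll R^{-2}$.
\item[(iii)] For every unit vector $e$, as $R\to\infty$ and $r\to0$ in any manner,
$$\int_{R\leq\xi_m<2R}\langle rm,e\rangle^2\,d\nu\longrightarrow\frac{\log2}{2\pi^2}.$$
\end{itemize}
\end{Lem}
\begin{proof}
A sector of aperture $\vartheta$ contains $O(1+\vartheta P^2)$ primitive vectors of length at most $P$. Summing over dyadic $P\asymp|m|$, the values with $\xi_m<R_0$ contribute to (i) at most
$$\sum_{1\ll P\ll1/r}\frac rP\big(1+|I|P^2+rP\big)\ll r+|I|.$$
Now let $R\leq\xi_m<2R$ with $R\geq R_0$. The direction of $p$ is within $O(r)$ of $I$, and each $p$ serves $O(R/(r|p|))$ vectors $m$. Summing over dyadic $|p|\leq1/r$ gives $O(Rr^{-2}(r+|I|))$ vectors $m$, each with $\gamma_m\ll r^2R^{-3/2}$. Together with Lemma \ref{corridor}(ii), this proves (i) and (ii).

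For (iii), the vectors $m$ belonging to a given $p$ lie on two lines parallel to $p$. The sum of $1/\xi_m$ over them is $(2\log2+O(1/R))/(r|p|)$. By Lemma \ref{corridor}(ii) the integral equals
$$\frac{\log2}{2\pi}\;r^2\sum_{p\ {\rm primitive}}\frac{(1-2r|p|)_+^2}{r|p|}\,\frac{\langle p,e\rangle^2}{|p|^2}+O(1/R).$$
Primitive vectors have density $6/\pi^2$. So $r^2$ times the sum tends to $\frac6{\pi^2}\cdot\pi\int_0^{1/2}(1-2b)^2\,db=1/\pi$.
\end{proof}

\begin{flushleft}\textbf{Standard Families}\end{flushleft}

\begin{Def}
A standard pair $(f,\rho)$ consists of a curve
$$\theta=2\arccos w+f(w),\qquad|f'|\leq1,\quad{\rm Lip}(f')\leq1,$$
and a signed measure $\rho(w)\,dw$ on it. We write $\|\rho\|$ for the total variation of the function $\rho$, extended by zero to $\R$. A family $\cG$ is a collection of standard pairs indexed by a measure space. We put
$$Z(\cG)=\int\|\rho_\alpha\|\,d\alpha,\qquad A(\cG)=\int\|\rho_\alpha\|_{L^1}\,d\alpha\leq Z(\cG).$$
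The family also denotes the signed measure on $M$ which it defines.
\end{Def}

For example, $\nu$ is given by the family $\cG_\nu$ in which $\rho=1/2$ and $f$ is a uniformly distributed constant.

On a standard curve write $w=\cos t$, so that $1\leq d\theta/dt\leq3$. We use $\theta\in\R$ as a parameter, and a dot for $d/d\theta$. Then
\begin{equation}\label{dots}
\dot w=\frac{-\sin t}{2-f'(w)\sin t},\qquad\dot\phi_m=\dot w+r^{-1}\langle m,e_\theta\rangle .
\end{equation}
Fix $m$ and a real value of $\arg m$. The corresponding \emph{branch} is the set of points of the curve with $\theta$ near $\arg m$ whose next scatterer is $m$. Each $m$ gives at most two non-empty branches. Where $|\phi_m|<1$ we have $\dot\phi_m\asymp|m|/r$, and both functions in \eqref{dots} have Lipschitz constant $O(1)$ in $\theta$.

Every branch is an interval. Indeed, suppose that a nearer scatterer $m'$ were hit between two of its points. The non-zero lattice vectors $m'$ and $m-m'$ would be almost parallel to $e_\theta$, so $0<\dot\phi_{m'}<\dot\phi_m$ between the two points. Then $\phi_{m'}$ would change by less than $2$, and $m'$ would obstruct one of the two points.

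On a branch $B$ let $\theta=f^+(w')$ be the inverse of $\phi_m$. We have $(f^+)'=1/\dot\phi_m\ll r$ and ${\rm Lip}\,(f^+)'\ll r^3$. After an affine extension, $f^+$ defines a standard curve containing $\Phi(B)$. The image measure has density $\rho^+_B(w')=\rho(w)J$, where $J=|\dot w|/\dot\phi_m$. In this way $\Phi$ acts on families, and it preserves $A$. By Lemma \ref{corridor}(i) we have $\sup_BJ\ll\gamma_m$. Also $\Var_BJ\ll(r/|m|)^2\ll\gamma_m$. Hence
\begin{equation}\label{branch}
\|\rho_B^+\|\ll\gamma_m\big(\Var_B\rho+\sup\nolimits_B|\rho|\big).
\end{equation}

\begin{Lem}\label{LY}
For every family, $Z(\Phi^n\cG)\leq4^{-n}Z(\cG)+CA(\cG)$. For $R\geq1$, the set $\{\xi_m\geq R\}$ has absolute mass $O(R^{-3/2}Z(\cG))$.
\end{Lem}
\begin{proof}
Divide a curve into arcs $I$ of equal length $\vartheta$ in $t$. Each has length $\gg\vartheta^2$ in $w$, so $\sup_I|\rho|\leq\Var_I\rho+C\vartheta^{-2}\int_I|\rho|$. By \eqref{branch} and Lemma \ref{count}(i),
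$$\sum_B\|\rho_B^+\|\ll(r+\vartheta)\big(\|\rho\|+\vartheta^{-2}\|\rho\|_{L^1}\big).$$
Fix $\vartheta$ small and iterate to get the first statement. By Lemma \ref{corridor}(i), a branch with $\xi_m\geq R$ has length $O(1/R)$ in $w'$, and so length $O(\gamma_m/R)$ in $w$. The second statement follows from Lemma \ref{count}(ii).
\end{proof}

A \emph{dipole} of width $\Delta\leq1$ is a difference $(f_1,\rho)-(f_2,\rho)$ of standard pairs with $\|f_1-f_2\|_{C^1}\leq\Delta$. For a family of dipoles, $Z$ is again the integral of $\|\rho\|$.

\begin{Lem}\label{dipole}
The image under $\Phi$ of a dipole of width $\Delta$ is the sum of
\begin{itemize}
\item[(i)] a family of dipoles of width $O(r\Delta)$ with $Z\ll\|\rho\|$, in each of which both halves have hit the same scatterer;
\item[(ii)] a family $\cR$ of total mass zero with $Z(\cR)\ll\|\rho\|$ and $A(\cR)\ll\Delta\|\rho\|$.
\end{itemize}
\end{Lem}
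\begin{proof}
Pair the branches of the two curves which have the same $m$ and the same value of $\arg m$. Let $E$ be the intersection of their ranges of $w'$. Consider two points, one on each curve, with the same value $w'$ of $\phi_m$. The bounds on $d\theta/dt$ give $|t_1-t_2|\leq\Delta+|\theta_1-\theta_2|$. The equality of $\phi_m$ gives $|\theta_1-\theta_2|\,|m|/r\ll|t_1-t_2|$. Therefore
\begin{equation}\label{match}
|t_1-t_2|\ll\Delta,\qquad|\theta_1-\theta_2|\ll r\Delta/|m|.
\end{equation}
By \eqref{dots}, the values of $\dot w$ and of $\dot\phi_m$ at the two points differ by $O(\Delta)$. So $f_1^+$ and $f_2^+$, extended affinely from $E$, are $O(r\Delta)$ apart in $C^1$. Also $|J_2/J_1-1|\ll\Delta/\sin t_1$.

We take the dipoles $(f_1^+,\rho_1^+1_E)-(f_2^+,\rho_1^+1_E)$. The family $\cR$ consists of the pairs $(f_2^+,(\rho_1^+-\rho_2^+)1_E)$ and of the unmatched parts of the two images. Its total mass is zero, and the bounds for $Z$ follow from Lemma \ref{LY}. By \eqref{match},
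$$\sum\int_E|\rho_1^+-\rho_2^+|\,dw'\ll\int\Var_{[w-C\Delta,w+C\Delta]}\rho\;dw+\Delta\sup|\rho|\int\frac{dw}{\sin t}\ll\Delta\|\rho\|.$$

It remains to show that the unmatched points have measure $O(\Delta)$ in $w$. By symmetry consider the first curve. We may discard the points with $\sin t_1<C\Delta$. Any other point, with next scatterer $m$, has a partner on the second curve with the same value of $\phi_m$, and \eqref{match} holds. The point is unmatched only if the partner hits a nearer scatterer $m'$, which the point itself misses. By \eqref{match} the two values of $\phi_{m'}$ differ by $O(\Delta)$. So $1-C\Delta\leq|\phi_{m'}|<1$ at the partner. For each branch of the second curve, this confines $\theta_1$ to two intervals of length $O(r\Delta/|m'|)$. Moreover $\sin t_1\ll\sin t_2\ll\min(1,\xi_{m'}^{-1/2})$. The total measure in $w$ is thus $O(\Delta\sum\gamma_{m'})$, which is $O(\Delta)$ by Lemma \ref{count}(i).
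\end{proof}

The equidistribution of horocycles enters through the next lemma.

\begin{Lem}\label{cancel}
For every small $\Delta$ there are $k\geq1$ and $r_1>0$ with the following property. If $r<r_1$ and $\cG$ has total mass zero and $Z(\cG)\leq1$, then the measure $\Phi^k\cG$ is the sum of a family of dipoles of width $\Delta$ with $Z\ll1$, and a family $\cR$ of total mass zero with $Z(\cR)\ll1$ and $A(\cR)\ll\Delta$. The implied constants do not depend on $\Delta$.
\end{Lem}
\begin{proof}
{\bf Step (i)} The limiting chain forgets its initial state.

Haar measure is invariant under reflections. So in the coordinates $(\theta,w)$ the chain \eqref{chain} is the Markov chain
$$w_n=w_{n-1}-z(\Lambda_n,w_{n-1})_\perp,\qquad\theta_n=\theta_{n-1}+2\arccos w_n .$$
Let $P$ be its transition operator. The box $(w-1,w+1)\times(0,1/2)$ contains at most one primitive lattice point, since two of them would span with $0$ a triangle of area less than $1/2$. Such a point is $z(\Lambda,w)$. By Siegel's formula for primitive points, the law of $w_n$, given the past, dominates $3\pi^{-2}dw$ on $(-1,1)$. If $w_1,w_2$ are independent and uniform, then $2\arccos w_1+2\arccos w_2$ has a density bounded below on the circle. Hence $P^3((\theta,w),\cdot)\geq c\nu$ with an absolute constant $c>0$. For $|F|\leq1$, the function $P^kF$ is therefore within $2(1-c)^{\lfloor k/3\rfloor}$ of a constant.

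{\bf Step (ii)} The measure $\Phi^k\cG$ is weakly small.

Let $F$ be uniformly continuous on $M$ with $|F|\leq1$. Cut each curve of $\cG$ into arcs of length $2\arctan\eps$ in $\theta$, discarding the last incomplete one. Each arc is a beam. Replacing the measure on each arc by a multiple of $du$ with the same mass costs $O(\eps\|\rho\|)$ in all. By Proposition \ref{iterate}, the average of $F\circ\Phi^k$ over a beam differs by $o(1)$ from a value of $P^kF$, uniformly as $r\to0$. Since $\cG$ has total mass zero, Step (i) gives
\begin{equation}\label{weak}
\Big|\int F\,d(\Phi^k\cG)\Big|\ll(1-c)^{k/3}+o(1),
\end{equation}
where $o(1)$ depends only on $r$, $k$ and $F$.

{\bf Step (iii)} Collecting the curves.

Let $\psi_j$ be a partition of unity on the circle by tent functions with equally spaced nodes $c_j$, the spacing being between $\Delta/4$ and $\Delta/2$. Let $h_i$ be a similar partition on $[-1,1]$. Every pair $(f,\rho)$ of $\Phi^k\cG$ has $|f'|\ll r$. Split it into the pairs $(f,\psi_j(f(0))\rho)$, and in the $j$-th one replace $f$ by the constant $c_j$. For small $r$ the differences are dipoles of width $\Delta$.

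Add all densities on the curve $f=c_j$ to obtain $\rho_j$, and let $\cR$ consist of the pairs $(c_j,\rho_j)$. It has total mass zero, and both bounds for $Z$ follow from Lemma \ref{LY}. With $F_{ij}=\psi_j(\theta-2\arccos w)h_i(w)$ we have
$$\int\rho_jh_i\,dw=\int F_{ij}\,d(\Phi^k\cG)+O(r/\Delta).$$
By \eqref{weak} we can choose $k$, and then $r_1$, so that each of these $O(\Delta^{-2})$ numbers is at most $\Delta^3$ in absolute value. Since $\|\rho_j\|_{L^1}\leq\sum_i|\int\rho_jh_i|+C\Delta\|\rho_j\|$, we get $A(\cR)\ll\Delta$.
\end{proof}

\begin{Prop}\label{decay}
There are $r_0>0$ and $\lambda<1$ with the following property. If $r<r_0$, if $\cG$ has total mass zero, and if $F$ is a function of $m_0,\dots,m_l$ with $|F|\leq1$, then
$$\Big|\int F\circ\Phi^n\,d\cG\Big|\leq2\lambda^nZ(\cG)\qquad(n\geq0).$$
\end{Prop}
\begin{proof}
Let $E_n\leq1$ be the supremum of the left side over all $l$, $F$ and $\cG$ with $Z(\cG)\leq1$. Put $E_n=1$ for $n<0$. Suppose that $\cR$ has total mass zero, $Z(\cR)\leq1$ and $A(\cR)\leq a<1$. Let $i(a)=\lceil\log_4(1/a)\rceil$. Then
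\begin{equation}\label{small}
\Big|\int F\circ\Phi^n\,d\cR\Big|\ll aE_{n-i(a)}.
\end{equation}
This is trivial if $i(a)>n$, and otherwise it follows from $Z(\Phi^{i(a)}\cR)\ll a$.

Take $\Delta$ small, take $k$ from Lemma \ref{cancel}, and put $\lambda=2^{-1/k}$. We prove $E_n\leq2\lambda^n$ by induction. This is clear for $n\leq k$. Let $n>k$. Apply Lemma \ref{cancel} to $\cG$, and then apply Lemma \ref{dipole} repeatedly to the dipoles. At time $k+j$ this produces a family $\cR_j$ of total mass zero with
$$Z(\cR_j)\leq C^{j+1},\qquad A(\cR_j)\leq C^{j+1}a_j,\qquad a_j=\Delta(Cr)^{\max(j-1,0)}.$$
The dipoles which survive until time $n+l+1$ contribute nothing, because their two halves have equal mass and have hit the same scatterers since time $k$. If $k+j\leq n$, we bound the contribution of $\cR_j$ by \eqref{small}. Otherwise we bound it by $A(\cR_j)$. In both cases it is $O(C^ja_jE_{n-k-j-i(a_j)})$. Since $\lambda^{-k-j-i(a_j)}\ll2^ja_j^{-1/2}$, the induction hypothesis gives
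$$E_n\ll\lambda^n\sum_{j\geq0}(2C)^ja_j^{1/2}\ll\Delta^{1/2}\lambda^n$$
for small $r$. The implied constant does not depend on $\Delta$ or $k$. So the induction closes if $\Delta$ was chosen small enough.
\end{proof}

\begin{flushleft}{\bf Proof of Theorem \ref{mixing}:}\end{flushleft}
Group the pairs of $\Phi^k\cG_\nu$ according to the word $\mathbf m$ formed by the $k$ scatterers they have hit. This gives families $\cG_{\mathbf m}$ with $\sum_{\mathbf m}Z(\cG_{\mathbf m})\ll1$, by Lemma \ref{LY}. Apply Proposition \ref{decay} to $\cG_{\mathbf m}-\nu(\mathbf m)\cG_\nu$, with a function $F$ which may depend on $\mathbf m$, and sum over $\mathbf m$. \hfill$\Box$

\section{\bf Correlations of Flights and the Invariance Principle}

Put $Y_i=rm_i$. For $R=2,4,8,\dots$ let $Y_i^R=Y_i1_{\{R\leq|Y_i|<2R\}}$, and let $Y_i^1=Y_i1_{\{|Y_i|<2\}}$. These vectors have mean zero, because $\theta\mapsto\theta+\pi$ preserves $\nu$ and reverses $m$. Fix a unit vector $e$, and let
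$$c_j(R,R')=\int\langle Y_0^R,e\rangle\langle Y_j^{R'},e\rangle\,d\nu .$$

\begin{Lem}\label{cov}
For $j\geq1$ and $R\geq1$ we have $\nu\{|Y_0|\geq R,\ |Y_j|\geq R\}\ll R^{-5/2}$. Moreover
$$\sum_{j\geq1}\sum_{R,R'}|c_j(R,R')|\ll1 .$$
\end{Lem}
\begin{proof}
Let $\cG_R$ be the part of $\Phi\cG_\nu$ which comes from the branches with $Y_0^R\neq0$. For $R\geq R_0$, Lemma \ref{corridor}(i) shows that such an $m$ is reached from the curve $f=c$ only if $c$ is within $O(R^{-1/2})$ of $\arg m$ on the circle. By \eqref{branch} and Lemma \ref{count}(ii) we get $Z(\cG_R)\ll1/R$. For $R<R_0$ this bound follows from Lemma \ref{LY}. The first statement now follows from Lemma \ref{LY}.

Multiply each pair of $\cG_R$ by the constant $\langle rm,e\rangle$. The new family has total mass zero and $Z\ll1$. Proposition \ref{decay} and Lemma \ref{LY} give
$$|c_j(R,R')|\ll\min\big(R'\lambda^j,(R')^{-1/2}\big).$$
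By time reversal, $(m_i)$ and $(-m_{-i})$ have the same law, so $c_j(R,R')=c_j(R',R)$. Hence $\sum_j|c_j(R,R')|\ll\max(R,R')^{-1/3}$, which is summable over dyadic $R$ and $R'$.
\end{proof}

\begin{Prop}\label{discrete}
As $r\to0$ and $n\to\infty$ in any manner, the process
$$\frac{2\pi}{\sqrt{n\log n}}\sum_{i<nt}Y_i\qquad(0\leq t\leq1)$$
converges in distribution under $\nu$ to standard Brownian motion.
\end{Prop}
\begin{proof}
We use Bernstein's method of blocks. Put $R_1=\sqrt n/\log^3n$, and let $R_2\asymp\sqrt n\log^{1/4}n$ be a power of $2$. By Lemma \ref{count}(ii),
\begin{equation}\label{max}
\nu\Big\{\max_{i<n}|Y_i|\geq R_2\Big\}\ll\log^{-1/2}n .
\end{equation}
So we may replace $Y_i$ by $\bar Y_i=Y_i1_{\{|Y_i|<R_2\}}$. By Lemmas \ref{count} and \ref{cov}, uniformly in $b\geq1$,
\begin{equation}\label{var}
\int\Big\langle\sum_{i<b}\bar Y_i,e\Big\rangle^2d\nu=b\Big(\frac1{2\pi^2}+o(1)\Big)\log R_2=b\Big(\frac1{4\pi^2}+o(1)\Big)\log n .
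\end{equation}

Divide the indices into alternating long and short blocks, of lengths $b=\lfloor\log^2n\rfloor$ and $b'=\lfloor\log^{3/2}n\rfloor$. By Lemma \ref{cov}, a given block contains two terms with $|Y_i|\geq R_1$ with probability $O(b^2R_1^{-5/2})=O(n^{-6/5})$. Otherwise the sum of $|\bar Y_i|$ over the block is at most $R_2+bR_1=o(\sqrt{n\log n})$. So the oscillation inside the blocks is negligible. The sums over the long blocks are bounded by $bR_2$, and they satisfy Lindeberg's condition, because
$$\frac nb\cdot\frac{(bR_2)^2\,n^{-6/5}}{n\log n}\longrightarrow0 .$$

By Theorem \ref{mixing}, the joint law of the long blocks is within $O(n\lambda^{b'})=o(1)$ of that of independent copies. The same holds for the short blocks. By \eqref{var} and Kolmogorov's inequality, the short blocks contribute $o(\sqrt{n\log n})$ uniformly in $t$, in probability. The invariance principle for triangular arrays of independent variables \cite{P}, applied to the long blocks, completes the proof.
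\end{proof}

\begin{flushleft}{\bf Proof of Theorem \ref{plane}:}\end{flushleft}
First let the particle start at a collision, with law $\nu$, and take $n=\lceil3T\rceil$. In rescaled units the $i$-th flight has length $\tau_i=|Y_i|+O(r^2)$. By the mean free path formula its mean is $\bar\tau=(1-\pi r^2)/2$. Truncating $|Y_i|$ at a fixed level $R$ changes its mean by $O(1/R)$, and by Theorem \ref{mixing} a sum of at most $n$ truncated terms has variance $O(R^2n)$. Hence $n^{-1}\sum_{i<nt}\tau_i\to t/2$ in probability. By monotonicity the convergence is uniform in $t$. So the number of collisions up to time $tT$ is $2tT+o(T)$.

After $k$ collisions the displacement is $\sum_{i<k}Y_i+O(r^2)$. By \eqref{max}, the displacement during any one flight is $o(\sqrt{n\log n})$. Proposition \ref{discrete} now shows that $X_r(tT)/\sqrt{T\log T}$ converges to Brownian motion with variance $2/(4\pi^2)=\Sigma_2^2$.

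For the initial law of the theorem, the last collision before time $0$ has law $(\tau_0/\bar\tau)\nu$. This is within $O(r^2)$ of $2|Y_0|\nu$ in total variation. The density $2|Y_0|$ depends only on $m_0$, and it is uniformly integrable by Lemma \ref{count}(ii). By Theorem \ref{mixing}, the two laws of $(Y_i)_{b'\leq i<n}$ therefore differ by $o(1)$ in total variation. The first $b'$ flights have total length $o(\sqrt n)$ in probability under $\nu$, and by uniform integrability also under the new law. Hence the limit is the same. \hfill$\Box$

\end{document}
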